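\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\ol}{\overline}
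\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[A $p$-adic Sato--Tate theorem for families]{A $p$-adic Sato--Tate theorem for families and slopes of automorphic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\Q$ whose real points contain a compact maximal torus. We study the family of cuspidal automorphic representations of fixed regular weight and level $p^n$, and the $p$-adic valuations, or slopes, of their parameters at $p$.

We determine the limit distribution of the slopes as $n\to\infty$, uniformly in the odd prime $p$. It is obtained by averaging a Duistermaat--Heckman distributed weight under the Galois action on a random $p$-adic torus. When $p$ also grows, the Galois action becomes that of a random element of the Weyl group. This gives in every rank the uniform distribution of $U_p$-slopes that Liu, Wan and Xiao proved for $\GL_2$.

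The proof assumes a weak functorial lift to one general linear group. For split symplectic and orthogonal groups and quasi-split unitary groups over totally real fields, and $p$ large, the lift is supplied by the endoscopic classification. The corresponding statement for Hodge polygons is proved for every $G$ with no hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hecke eigenvalues of a cohomological automorphic form are algebraic numbers, so they have a size at every place of $\ol\Q$. At the archimedean places their statistics in families are well understood. Serre \cite{Ser97} treated modular forms, and Shin and Templier \cite{ST16} proved Plancherel and Sato--Tate equidistribution for all reductive groups with discrete series.

The $p$-adic size of the eigenvalues at $p$ is much less well understood. It governs the Newton polygons of automorphic Galois representations and the geometry of eigenvarieties, and the trace formula does not compute it. Buzzard and Gee \cite{BG16} survey the problem for $\GL_2$, where it has since seen great progress. In higher rank only bounds have been published, as far as we know.

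Our main result, Theorem~\ref{t:main}, is a $p$-adic counterpart of the theorem of Shin and Templier for their families of level $p^n$.

\subsection{Sato--Tate theorem for slopes}
Let $G$ be a connected reductive group over $\Q$ such that $G(\R)$ has a compact maximal torus. Let $V$ be an irreducible algebraic representation with regular highest weight $\lambda$. For an odd prime $p$, let $\cF_{p,n}$ be the multiset of cuspidal representations $\pi$ of weight $V$, of principal level $p^n$ at $p$ and of fixed level elsewhere. As in \cite{ST16}, each $\pi$ is counted with its automorphic multiplicity times the dimension of its space of fixed vectors.

Write $\fa$ for the real span of the weight lattice and $\Omega$ for the Weyl group. The component $\pi_p$ has a \emph{Newton point} $\nu(\pi)\in\fa/\Omega$, which records the $p$-adic valuation of the central character of its supercuspidal support. For a principal series of a split group it is the vector of normalized $U_p$-slopes. For a unitary group split at $p$, its coordinates are, up to a sign and a shift, the slopes of Frobenius on the potentially semistable Galois representation attached to $\pi$ \cite{Car14}. Put
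\[
\hmu^{\rm count}_{p,n}:=\frac1{|\cF_{p,n}|}\sum_{\pi\in\cF_{p,n}}\delta_{\nu(\pi)}.
\]

The limit involves one real and one $p$-adic coadjoint orbit. Let $\hmu^{\rm DH}$ be the Duistermaat--Heckman probability measure on $\fa$ of the coadjoint orbit through $\lambda+\rho$ of the compact form of $G$. A maximal torus $T$ over $\Q_p$ defines a Galois action on $\fa$. Let $\av_T$ be the average under this action, and let $\hmu_T$ be the image of $\hmu^{\rm DH}$ in $\fa/\Omega$ under $\av_T$. Finally let $L^*$ be the dual of the Lie algebra of $G$ over $\Z_p$, with its Haar probability measure, and let $T_X$ be the centralizer of a regular semisimple $X\in L^*$. Define
\begin{equation}\label{e:mup}
\hmu_p:=\int_{L^*}\hmu_{T_X}\,dX .
\end{equation}

\begin{thm}\label{t:main}
Let $(p_k,n_k)$ be a sequence with $p_k$ an odd prime and $n_k\to\infty$. Assume that the members of $\cF_{p_k,n_k}$ lift to a general linear group in the sense of Hypothesis~\ref{h:lift}. Then for every bounded continuous function $f$ on $\fa/\Omega$,
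\[
\lim_{k\to\infty}\bigl(\hmu^{\rm count}_{p_k,n_k}(f)-\hmu_{p_k}(f)\bigr)=0 .
\]
\end{thm}

The arithmetic quotient need not be compact, and $G$ need not be quasi-split or tame at $p$. No relation between $p_k$ and $n_k$ is imposed.

If $G$ is unramified at $p$, Frobenius acts on its based root datum by an automorphism $\theta$. Let $\hmu^{\rm ST}_\theta$ be the law of the average of $\xi$ under the powers of $w\theta$, where $\xi$ has law $\hmu^{\rm DH}$ and $w$ is uniform in $\Omega$. We call it the \emph{$p$-adic Sato--Tate measure}.

\begin{cor}\label{c:main}
Suppose that $G$ as above is the restriction of scalars from a totally real field of a split symplectic, split special orthogonal or quasi-split unitary group.
\begin{enumerate}[(i)]
\item For every sufficiently large prime $p$, we have $\hmu^{\rm count}_{p,n}\to\hmu_p$ as $n\to\infty$.
\item If $p_k\to\infty$ through primes with Frobenius $\theta$, and $n_k\to\infty$, then $\hmu^{\rm count}_{p_k,n_k}\to\hmu^{\rm ST}_\theta$.
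\end{enumerate}
\end{cor}

The corollary uses the endoscopic classification \cite{Art13,Mok15} and has the same foundational status as those works.

For Siegel modular forms of genus $g$, part (ii) reads as follows. Draw $(\xi_1,\dots,\xi_g)$ from $\hmu^{\rm DH}$ and draw a signed permutation of $g$ letters. A positive cycle contributes the mean of its $\xi_i$, a negative cycle contributes $0$, and each contribution is repeated as many times as the cycle is long. This has the shape of the Shimura--Taniyama formula for the slopes of a CM motive, with the CM type replaced by a continuous variable.

\subsection{Slopes of $U_p$-operators}
Theorem~\ref{t:main} is proved one $X$ at a time. Let $A$ be the maximal split subtorus of $T_X$, and let $P=MN$ be a parabolic subgroup whose Levi factor $M$ is the centralizer of $A$. The orbit method attaches to $p^{-n}X$ a summand $Y$ of the middle cohomology of level $p^n$. This space carries an integral structure, and an operator $U_\eta$ for each dominant cocharacter $\eta$ of $A$. When $T_X$ is split, $Y$ comes from principal series with wildly ramified character and the $U_\eta$ are the usual $U_p$-operators. Let $\rho_N$ be the half sum of the roots in $N$, and let $\kappa_\eta$ be the law of $\langle\xi-\rho_N,\eta\rangle$ when $\xi$ has law $\hmu^{\rm DH}$.

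\begin{thm}\label{t:U}
Fix an odd prime $p$, a regular semisimple $X\in L^*$ and $\eta$, and let $n\to\infty$.
\begin{enumerate}[(i)]
\item {\rm(Hodge polygon)} Let $\epsilon>0$ be small and $m=\lfloor\epsilon n\rfloor$. The valuations of the elementary divisors of $U_\eta^m$ on $Y$, divided by $m$, are equidistributed for $\kappa_\eta$.
\item {\rm(Newton polygon)} Under Hypothesis~\ref{h:lift}, the slopes of $U_\eta$ on $Y$ are equidistributed for $\kappa_\eta$.
\end{enumerate}
\end{thm}

For $\GL_2$ the measure $\hmu^{\rm DH}$ is uniform on an interval. In that case the uniform distribution of slopes is a consequence of the halo conjecture of Coleman--Mazur and Buzzard--Kilford \cite{BK05}, in the precise form established for definite quaternion algebras by Liu, Wan and Xiao \cite{LWX17}, following \cite{WXZ17}. Ren and Zhao \cite{RZ} treated Hilbert modular forms at split primes and completed the case of the eigencurve. The analogue for towers of curves is Wan's slope uniformity conjecture \cite{Wan}; see \cite{DWX16}. The related conjecture of Gouv\^ea \cite{Gou01} on $\GL_2$ in the weight aspect is addressed in \cite{LTXZ,Wang}.

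The closest work in higher rank is that of Ye \cite{Ye} on definite unitary groups. She finds the order of growth of the Newton polygon, using \cite{JN19} for the lower bound. In \cite{LWX17} the lower bound touches the Newton polygon at infinitely many points. Ye explains that in higher rank her two bounds meet nowhere and cannot be expected to. Our argument does not need such points of contact and does not use eigenvarieties.

\begin{rem}
We obtain no rate of convergence, and we do not prove the halo conjecture itself. We treat neither $p=2$ nor the weight aspect. For exceptional groups Theorem~\ref{t:main} is conditional. What holds for them unconditionally is Theorem~\ref{t:U}.(i), and with it an asymptotic lower bound for the Newton polygon.
\end{rem}

\subsection{Outline of proofs}
The element $p^{-n}X$ defines a Heisenberg representation of a congruence subgroup. For $m$ up to a small multiple of $n$, the operator $U_\eta^m$ changes the polarization of this representation, so it is essentially a finite Fourier transform. The elementary divisors of a Fourier matrix are known. Combined with the weights of $V$ they produce $\hmu^{\rm DH}$, by Kirillov's character formula. L\"uck's approximation theorem transports the computation from the coefficient system to its cohomology. This gives Theorem~\ref{t:U}.(i).

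The difficulty is to pass from elementary divisors to eigenvalues. A cyclic shift with slowly varying weights shows what can go wrong. The elementary divisors of its first powers are spread out like the weights, yet all its eigenvalues have the same valuation. We exclude this in two steps.

First, we know the distance from a lattice $\Lambda$ to $U_\eta^m\Lambda$ and to $U_\eta^{2m}\Lambda$ in the building of $\GL(Y)$, and the second distance is nearly twice the first. By non-positive curvature the orbit of $\Lambda$ stays nearly geodesic up to time $Rm$, for any fixed $R$.

Second, we bound the congruences between eigenforms. Rankin--Selberg theory shows that Hecke operators of size polynomial in the level already span the relevant Hecke algebra. By the product formula, the sum of the Hecke eigenlattices then has colength $O(n\dim Y)$ in $\Lambda$. Hence the orbit of $\Lambda$ attains its asymptotic speed by time $O(n)$. The two ranges of time overlap, and this forces the Newton polygon to equal the Hodge polygon in the limit.

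\subsection{Notation}
We regard $\ol\Q$ as a subfield of $\C$. For each $p$ we fix $\iota:\C\simeq\ol\Q_p$ and write $v$ for the valuation with $v(p)=1$. The letter $E$ denotes a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$. Lengths of $\cO$-modules are normalized by $\len(\cO/p)=1$, so that they do not change when $E$ is enlarged.

We argue along sequences and omit the index. The constants $c$, $C$, and those implied in $O(\cdot)$, do not depend on the index. Assertions are meant to hold when the index is large.

\subsection{Structure of the paper}
Section~\ref{s:meas} defines the families and the measures. Section~\ref{s:lat} contains the linear algebra, including a criterion for Newton and Hodge polygons to agree. Section~\ref{s:types} is local representation theory, and Section~\ref{s:coh} computes Hodge polygons on cohomology. These sections are unconditional. The hypothesis is stated and checked for classical groups in Section~\ref{s:funct}. It is used in Section~\ref{s:cong} to bound congruences. Section~\ref{s:proof} concludes.

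\section{Newton points and limit measures}\label{s:meas}

\subsection{Families of automorphic representations}
Fix a smooth affine model of $G$ over $\Z$ which is reductive at almost all primes \cite[\S8.1]{ST16}, and a neat principal congruence subgroup $K\subset G(\widehat\Z)$. Let $\fg=\Lie G(\Q_p)$ and let $L\subset\fg$ be the Lie algebra of the model. For $p$ odd and $j\ge1$ put
\[
K(j):=\ker\bigl(G(\Z_p)\to G(\Z/p^j)\bigr)=\exp(p^jL).
\]
We identify $\fg$ with its dual by a fixed invariant non-degenerate symmetric form $\langle\,,\rangle$ defined over $\Q$. Then $L^*$ is a lattice in $\fg$, equal to $L$ for large $p$.

The representation $V$ is defined over a number field $E_0\subset\C$. Let $K_\infty\subset G(\R)$ be a maximal compact subgroup and put $q=\frac12\dim G(\R)/K_\infty$. The family $\cF_{p,n}$ consists of the cuspidal $\pi$ such that $\pi_\infty\otimes V$ has non-zero relative Lie algebra cohomology. The multiplicity of $\pi$ is $m(\pi)\dim(\pi^\infty)^{K(n)K^p}$. Since $\lambda$ is regular, $\pi_\infty$ is a discrete series representation, and the cohomology is one-dimensional and lies in degree $q$.

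\subsection{Newton points}
Let $(M,\sigma)$ be the supercuspidal support of $\pi_p$ for normalized induction. Let $A$ be the maximal split torus in the centre of $M$, and $\omega_\sigma$ the central character of $\sigma$. Define $\nu\in X^*(A)_\R$ by
\[
\langle\nu,\eta\rangle=v\bigl(\iota\,\omega_\sigma(\eta(p))\bigr),\qquad\eta\in X_*(A).
\]
The space $X^*(A)_\R$ is also the real span of the rational characters of $M$. It therefore embeds in $X^*(T)_\R\simeq\fa$ for any maximal torus $T$ of $M$. The image of $\nu$ in $\fa/\Omega$ is $\nu(\pi)$.

If $A$ is the maximal split subtorus of $T$, the image of this embedding is the space of Galois invariants. In that case $\av_T$ is identified with restriction to $A$.

\subsection{The limit measures}
By Kirillov's character formula, $\hmu^{\rm DH}$ is the law of
\begin{equation}\label{e:DH}
\xi_0+\sum_{\alpha>0}\bigl(\tfrac12-t_\alpha\bigr)\alpha .
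\end{equation}
Here $\xi_0$ is uniform among the weights of $V$ counted with multiplicity, the $t_\alpha$ are uniform in $[0,1]$, and all are independent. The reader may take this as the definition. The measure is $\Omega$-invariant.

\begin{lem}\label{l:ST}
As $p\to\infty$ through primes with Frobenius $\theta$, we have $\hmu_p\to\hmu^{\rm ST}_\theta$.
\end{lem}

\begin{proof}
Outside a set of measure $O(1/p)$, the reduction of $X$ is regular semisimple. Then $T_X$ is unramified, and Frobenius acts on its characters by some $w\theta$. The maximal tori of this type over $\mathbb F_p$ number $|G(\mathbb F_p)|/(|T_X(\mathbb F_p)|\,|Z_\Omega(w\theta)|)$. The Lie algebra of each has $p^{\dim T_X}(1+O(1/p))$ regular elements. So the probability of the $\Omega$-conjugacy class of $w\theta$ tends to $1/|Z_\Omega(w\theta)|$, which is its density in $\Omega\theta$.
\end{proof}

\section{Background materials on lattices}\label{s:lat}

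\subsection{Relative position}
Let $\Lambda,\Lambda'$ be lattices in an $E$-vector space $Y$ of dimension $D$. There is a basis $(e_i)$ of $\Lambda$ such that $(x_ie_i)$ is a basis of $\Lambda'$ for some scalars $x_i$. Write $a_1(\Lambda,\Lambda')\ge\dots\ge a_D(\Lambda,\Lambda')$ for the numbers $v(x_i)$. The \emph{slopes} of $g\in\GL(Y)$ are the valuations of its eigenvalues, in decreasing order. We use four standard facts.
\begin{enumerate}[(L1)]
\item If $\Lambda'$ is replaced by a sublattice, each $a_i$ weakly increases, and the increments add up to the colength. The same holds with opposite sign for $\Lambda$.
\item If $Y'\subset Y$ has codimension $j$, then $a_{i+j}(\Lambda,\Lambda')\le a_i(\Lambda\cap Y',\Lambda'\cap Y')\le a_i(\Lambda,\Lambda')$.
\item The partial sums of the slopes of $g$ are at most those of the $a_i(\Lambda,g\Lambda)$, and the total sums are equal.
\item The function $d(\Lambda,\Lambda')=\bigl(D^{-1}\sum a_i(\Lambda,\Lambda')^2\bigr)^{1/2}$ is the distance in the extended building of $\GL(Y)$. This is a CAT(0) space \cite{BT72}, so it satisfies Ptolemy's inequality \cite{FLS07}
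\[
d(x_1,x_3)\,d(x_2,x_4)\le d(x_1,x_2)\,d(x_3,x_4)+d(x_2,x_3)\,d(x_1,x_4).
\]
\end{enumerate}

\begin{lem}\label{l:fourier}
Let $\zeta$ be a root of unity of order $p^e$. The elementary divisors of the matrix $(\zeta^{ij})_{0\le i,j<p^e}$ have valuations $ek/p^e+O(1)$ for $0\le k<p^e$. The implied constant is absolute.
\end{lem}

\begin{proof}
Replace the monomials $x^j$ by the polynomials $\prod_{l<k}(x-\zeta^l)$. This is a unitriangular change of basis over $\Z[\zeta]$. The value of the $k$-th polynomial at $\zeta^i$ is a root of unity times $\binom ik_{\!\zeta}\prod_{l=1}^k(\zeta^l-1)$. The Gaussian binomial coefficients form another integral unitriangular matrix. So the valuations we want are $\sum_{l=1}^kv(\zeta^l-1)$.

For $0\le s<e$, the number of $l\le k$ exactly divisible by $p^s$ is $k(p-1)p^{-s-1}+O(1)$. Each of them contributes $p^{s+1-e}/(p-1)$. Summing over $s$ proves the lemma.
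\end{proof}

\subsection{Newton polygon versus Hodge polygon}

\begin{prop}\label{p:NH}
Consider a sequence of vector spaces $Y$ of dimension $D$, with lattices $\Lambda$, automorphisms $U$ and integers $m\ge1$. The prime $p$ may vary. Let $\kappa$ be a probability measure on $\R$, and assume the following.
\begin{enumerate}[(i)]
\item $p^C\Lambda\subset U\Lambda\subset p^{-C}\Lambda$.
\item For $j=1$ and $j=2$, the numbers $a_i(\Lambda,U^{jm}\Lambda)/jm$ are equidistributed for $\kappa$.
\item There is a $U$-stable decomposition $Y=\bigoplus Y_x$ such that the minimal polynomial of $U$ on each $Y_x$ has degree at most $C$, and $\bigoplus(\Lambda\cap Y_x)$ has colength $O(mD)$ in $\Lambda$.
\end{enumerate}
Then the slopes $s_i$ of $U$ are equidistributed for $\kappa$.
\end{prop}

\begin{proof}
\emph{Step 1. A lattice adapted to $U$.}
By (i) the slopes lie in $[-C,C]$. Factor the minimal polynomial of $U$ on $Y_x$ according to the valuations of its roots. Two roots of different valuations have a difference of valuation at most $C$, so the resultants of the factors have valuation $O(1)$. Hence the projector onto the part $Y_{x,s}$ of slope $s$ is a polynomial in $U$ of bounded degree with coefficients in $p^{-O(1)}\cO$. By (i) it maps $\Lambda\cap Y_x$ into $p^{-O(1)}\Lambda$.

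Let $u$ be an eigenvalue on $Y_{x,s}$. There $U/u$ satisfies a monic polynomial over $\cO$ of degree at most $C$ with unit constant term. So the lattice $\sum_{0\le j<C}(U/u)^j(\Lambda\cap Y_{x,s})$ is stable under $(U/u)^{\pm1}$, and it lies in $p^{-O(1)}\Lambda$. Take the direct sum of these lattices and multiply it by a bounded power of $p$. By (iii) we obtain $\Lambda'\subset\Lambda$ of colength $O(mD)$ with $a_i(\Lambda',U^j\Lambda')=js_i$ for all $j\ge1$. By (L1),
\begin{equation}\label{e:close}
\sum_i\bigl|a_i(\Lambda,U^{Rm}\Lambda)-Rm\,s_i\bigr|=O(mD)
\end{equation}
uniformly in the integer $R\ge1$.

\emph{Step 2. The orbit of $\Lambda$ is nearly geodesic.}
Put $d_R=d(\Lambda,U^{Rm}\Lambda)/m$ and $\delta=(\int t^2\,d\kappa)^{1/2}$. We claim that $d_R\to R\delta$ for each fixed $R$. For $R=1,2$ this follows from (i) and (ii). The triangle inequality gives $\limsup d_R\le R\delta$, which settles the case $\delta=0$. Otherwise apply (L4) to the images of $\Lambda$ under $1,U^m,U^{Rm},U^{(R+1)m}$. This gives
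\[
d_R^2\le d_1^2+d_{R-1}\,d_{R+1}.
\]
By induction $\liminf d_{R+1}\ge(R^2-1)\delta/(R-1)=(R+1)\delta$, as claimed.

\emph{Step 3. Conclusion.}
The terms in \eqref{e:close} are $O(Rm)$, so $d_R^2=R^2D^{-1}\sum s_i^2+O(R)$. Since $R$ is arbitrary, Step 2 shows that $D^{-1}\sum s_i^2\to\delta^2$. Put $h_i=a_i(\Lambda,U^m\Lambda)/m$. By (L3) and summation by parts, $\sum s_i(h_i-s_i)\ge0$. Therefore
\[
\frac1D\sum(h_i-s_i)^2\le\frac1D\sum h_i^2-\frac1D\sum s_i^2\longrightarrow0 .
\]
The $h_i$ are equidistributed for $\kappa$, and hence so are the $s_i$.
\end{proof}

\section{Types attached to regular semisimple elements}\label{s:types}

The constructions of this section come from Howe's Kirillov theory \cite{How77} and from the theory of covers of Bushnell and Kutzko \cite{BK98}. We include the proofs because we need integral structures and uniformity in $p$.

\subsection{Basic setup}\label{sub:setup}
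From now on we consider a sequence of triples $(p,n,X)$, with $p$ odd, $n\to\infty$ and $X\in L^*$ regular semisimple. It is of one of two kinds.
\begin{enumerate}[(a)]
\item The prime $p$ and the element $X$ are fixed.
\item We have $p\to\infty$, the reduction of $X$ is regular semisimple, and $X^*(T_X)$ with its roots and Galois action is independent of the index.
\end{enumerate}
Put $T=T_X$ and $\ft=\Lie T$, and let $A$ and $P=MN$ be as in the introduction. A cocharacter of $A$ is \emph{dominant} if it is non-negative on the set $\Phi_N$ of absolute roots of $T$ in $N$. In case (b) the torus $T$ extends over $\Z_p$, and $L$ is the direct sum of its weight spaces for $A$.

\subsection{Polarizations}
Put $b=\lceil 2n/5\rceil$. Modulo $p^nL$, the group law on $K(b)$ is $Z+Z'+\frac12[Z,Z']$ in logarithmic coordinates. Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$, and put
\[
\psi_X(\exp Z)=\psi(p^{-n}\langle X,Z\rangle),\qquad B(Z,Z')=p^{-n}\langle X,[Z,Z']\rangle .
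\]
Let $\fj\subset p^bL$ be a lattice which is its own orthogonal in $p^bL$ for $B$ modulo $\Z_p$. Then $\fj\supset p^{n-b}L$, so $[p^bL,p^bL]\subset p\fj$. Thus $\exp\fj$ is a normal subgroup of $K(b)$, and $\psi_X$ is a character of it.

The orbit method for $K(b)/K(n)$, a $p$-group of class two, says that $\tau=\tau_X=\Ind_{\exp\fj}^{K(b)}\psi_X$ is irreducible and independent of $\fj$. It also says that the set of $X$ giving a prescribed $\tau$ has measure $(\dim\tau)^2/[K(b):K(n)]$. So for every finite-dimensional representation $W$ of $K(b)/K(n)$,
\begin{equation}\label{e:kirillov}
\dim W=[K(b):K(n)]\int_{L^*}\frac{\dim\Hom_{K(b)}(\tau_X,W)}{\dim\tau_X}\,dX .
\end{equation}

The form $B$ has radical $\ft$ and is symplectic on $\ft^\perp$. Choose a self-dual lattice $\fl\subset\ft^\perp$ which is the sum of its weight spaces for $A$ and satisfies
\[
\fl\subset p^{\lfloor n/2\rfloor-c}L .
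\]
In case (a), rescale one of two fixed lattices, according to the parity of $n$. In case (b), rescale $L\cap\ft^\perp$ if $n$ is even. If $n$ is odd, rescale the preimage in $L\cap\ft^\perp$ of a graded Lagrangian subspace of its reduction.

Call $z\in A(\Q_p)$ \emph{short} if $z\fl\subset p^bL$. For fixed $\eta$ and small $\epsilon$, the element $\eta(p)^m$ is short when $0\le m\le2\epsilon n$. For short $z$ the lattice $\fj_z=(\ft\cap p^bL)\oplus z\fl$ is its own orthogonal in $p^bL$. Put $J_z=\exp\fj_z$ and $J=J_1$. Conjugation by $z$ carries $(J,\psi_X)$ to $(J_z,\psi_X)$.

Let $e$ be the idempotent attached to $(J,\psi_X)$, and let $u$ span the line $e\tau$. Define
\[
u_z=\sum_{y\in J_z/(J\cap J_z)}\psi_X(y)^{-1}\,yu,\qquad\Lambda_z=\cO[K(b)]\,u_z\subset\tau .
\]
The vector $u_z$ spans the $(J_z,\psi_X)$-eigenspace of $\tau$.

\begin{lem}\label{l:pol}
Let $\eta$ be dominant and let $z=\eta(p)^m$ be short. Then $eu_z=u$, and the numbers $a_i(\Lambda_1,\Lambda_z)$ are $O(m)$. If $m\to\infty$, the numbers $a_i(\Lambda_1,\Lambda_z)/m$ are equidistributed for the law of $\sum_{\alpha\in\Phi_N}t_\alpha\langle\alpha,\eta\rangle$.
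\end{lem}

\begin{proof}
The pairing $(x,y)\mapsto\psi_X(x^{-1}y^{-1}xy)$ between $J/(J\cap J_z)$ and $J_z/(J\cap J_z)$ is perfect, because $\fl$ and $z\fl$ are self-dual. The group $J$ acts on $yu$ by $\psi_X$ times the character paired with $y$. Hence $eu_z=u$.

Let $g$ run over $K(b)/JJ_z$. The vectors $g\,\psi_X(y)^{-1}yu$ form a basis of $\Lambda_1$, and the vectors $g\,\psi_X(x)^{-1}xu_z$ form a basis of $\Lambda_z$. For each $g$ the transition matrix is the character table of
\[
J/(J\cap J_z)\simeq\bigoplus_{\alpha\in\Phi_N}\Z/p^{m\langle\alpha,\eta\rangle}.
\]
It is a tensor product of the matrices in Lemma~\ref{l:fourier}, and the result follows.
\end{proof}

\subsection{The operators $U_\eta$}
Let $\pi$ be a smooth representation of $G(\Q_p)$. Evaluation at $u$ identifies $\Hom_{K(b)}(\tau,\pi)$ with $e\pi$. For dominant $\eta$, let $U_\eta$ be the operator $e\,\eta(p)\,e$ on this space.

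\begin{lem}\label{l:U}
\begin{enumerate}[(i)]
\item We have $U_{\eta+\eta'}=U_\eta U_{\eta'}$, and each $U_\eta$ is invertible.
\item If $z=\eta(p)$ is short, then $(U_\eta\phi)(u_z)=z\,\phi(u)$ for all $\phi\in\Hom_{K(b)}(\tau,\pi)$.
\item Let $\pi$ be irreducible. The minimal polynomial of $U_\eta$ has degree at most $|\Omega|$. Every joint eigenvalue has the form $\eta\mapsto(\delta_P^{1/2}\omega_\sigma)(\eta(p))$, where $(M,\sigma)$ represents the supercuspidal support of $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be short. Since $\tau$ is also induced from $J_z$, there is a unique $\phi'$ with $\phi'(u_z)=z\phi(u)$, and $\phi\mapsto\phi'$ is bijective. Applying $e$ gives $\phi'=U_\eta\phi$. This proves (ii).

The Lie ring $\fj_1$ is graded by the weights of $A$. So $J$ has an Iwahori decomposition relative to $P$, and $\psi_X$ is trivial on the two unipotent factors. It follows that $U_\eta w=\int_{J\cap N}x\,\eta(p)w\,dx$ for $w\in e\pi$, and therefore $U_{\eta+\eta'}=U_\eta U_{\eta'}$. The monoid of dominant cocharacters is finitely generated, and its generators give short elements. This proves (i).

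By the integral formula, the map from $e\pi$ to the Jacquet module $\pi_N$ intertwines $U_\eta$ with $\eta(p)$. Its kernel is killed by powers of $U_\eta$ when $\eta$ is strictly dominant, so it is injective. For irreducible $\pi$ the length of $\pi_N$ is at most $|\Omega|$. It remains to show that an irreducible representation $\sigma$ of $M(\Q_p)$ containing $\psi_X|_{J\cap M}$ is supercuspidal.

Suppose that it is not. Then $\sigma$ embeds in a representation induced from a proper parabolic subgroup of $M$. By Mackey's formula there is a conjugate $Q$ of that subgroup, with nilradical $\fu$, such that $\psi_X$ is trivial on $\exp(\fu\cap p^{n-b}L)$. This means that $\langle X,\fu\cap L\rangle\subset p^b\Z_p$. Since $\fu\cap L$ is saturated in $L$, some element of $X+p^bL^*$ is orthogonal to $\fu$. Its orthogonal projection $X'$ to $\fm=\Lie M$ lies in $\Lie Q$ and in $X+p^{b-c}L$.

In both cases (a) and (b), an element this close to $X$ is regular semisimple and its centralizer has split rank $\dim A$. But the centralizer of $X'$ is a maximal torus of $Q$. It contains the split centre of a Levi factor of $Q$, whose dimension exceeds $\dim A$. This is a contradiction.
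\end{proof}

\section{Hodge polygons on cohomology}\label{s:coh}

\subsection{Notation}
For a compact open subgroup $K'\subset K$, put $S_{K'}=G(\Q)\backslash G(\A)/K_\infty K'$. A continuous representation $W$ of $K(b)$ defines a local system on $S_{K(b)K^p}$. Write $H^i(W)$ for its cohomology, and $H^i_\partial(W)$ for the cohomology of the Borel--Serre boundary. The Euler characteristic $\chi$ of $S_{K(b)K^p}$ is a fixed non-zero multiple of $[K:K(b)K^p]$, of sign $(-1)^q$ \cite{Har71}. Put
\[
\mathcal H=\varinjlim_jH^q(S_{K(j)K^p},V_E),\qquad Y=\Hom_{K(b)}(\tau,\mathcal H)=H^q(\tau^\vee\otimes V_E),
\]
and $D=|\chi|\dim\tau\dim V$. The space $\mathcal H$ is a smooth representation of $G(\Q_p)$, so the operators $U_\eta$ act on $Y$.

Let $Y_!\subset Y$ be the image of cohomology with compact support. Interior classes come from the discrete spectrum. Since $\lambda$ is regular, they come from representations that are tempered at infinity, and these are cuspidal \cite{Wal84}. So through $\iota$,
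\begin{equation}\label{e:cusp}
Y_!\otimes_E\C\simeq\bigoplus_{\pi}\Bigl(\Hom_{K(b)}(\tau,\pi_p)\otimes(\pi^{p,\infty})^{K^p}\Bigr)^{\oplus m(\pi)},
\end{equation}
where $\pi$ runs over the distinct members of $\cF_{p,n}$.

\subsection{Betti numbers and torsion}
The next lemma combines L\"uck's approximation theorem \cite{Luc94} with the determinant bound for torsion of Gabber and Soul\'e \cite{Sou99}.

\begin{lem}\label{l:luck}
Let $\Lambda$ be any $K(b)$-stable lattice in $\tau^\vee$. The rank of $H^i(\Lambda)$ for $i\ne q$, and of $H^i_\partial(\Lambda)$ for all $i$, is $o(D)$. For all $i$, the torsion of $H^i(\Lambda)$ and of $H^i_\partial(\Lambda)$ has length $O(D)$, uniformly in $\Lambda$.
\end{lem}

\begin{proof}
Fix a finite cell structure on the Borel--Serre compactification of $S_K$, with the boundary as a subcomplex. Let $W$ be the representation of $K$ induced from $\tau^\vee$. By Shapiro's lemma, $H^*(\Lambda)$ is the cohomology of a complex $C^\bullet$ whose terms are fixed powers of a stable lattice in $W$. The differentials $d$ are fixed matrices over the integral group rings of the fundamental groups of $S_K$. So are their formal adjoints $d^*$.

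The representation $W$ is monomial over $\Z[\mu_{p^n}]$, and all its Galois conjugates are unitary. Hence $d^*d$ is semisimple and has the same kernel as $d$. The product $\beta$ of its non-zero eigenvalues on $C^i$ lies in $\Z[\mu_{p^n}]$, and the conjugates of $\beta$ are at most $C^D$ in absolute value. There is only one prime above $p$ in this ring, so $v(\beta)=O(D)$. Let $I\subset C^{i+1}$ be the saturation of $dC^i$. The composite
\[
C^i/\ker d\xrightarrow{\ d\ }I\xrightarrow{\ d^*\ }C^i/\ker d
\]
has determinant $\beta$. So $I/dC^i$, which is the torsion of $H^{i+1}(\Lambda)$, has length at most $v(\beta)$.

For the ranks, consider the Laplacian $dd^*+d^*d$ on the sum of the Galois conjugates of $W$. Its characteristic polynomial has integer coefficients. The character of $W$ vanishes outside $K(b)K^p$, so each normalized moment of the Laplacian eventually equals the corresponding $L^2$-moment. These are the two inputs of L\"uck's proof. It shows that $\dim H^i(\tau^\vee)/\dim W$ tends to the $i$-th $L^2$-Betti number of $S_K$, which is zero for $i\neq q$ \cite{Bor85,CG85}.

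The same arguments apply to the boundary. Each face is aspherical. Its fundamental group injects into that of the ambient component and has an infinite normal nilpotent subgroup. So the faces are $L^2$-acyclic \cite{CG86}, and by Mayer--Vietoris so is the boundary.
\end{proof}

We now bring in $V$, using the fact that $K(b)$ acts on it trivially modulo a large power of $p$. A congruence of this kind is used for $\GL_2$ in \cite{WXZ17}. Choose a lattice $\cL=\bigoplus\cL_\xi$ in $V_E$, graded by the weights $\xi$ of $A$, such that
\[
(k-1)\cL\subset p^{b-c}\cL\qquad(k\in K(b)).
\]
In case (a) any fixed graded lattice will do. In case (b) we take the lattice given by an integral model of $V$.

Put $h=\lfloor n/20\rfloor$. Call a lattice in $\tau^\vee\otimes V_E$ \emph{moderate} if it has the form $\bigoplus\Lambda^\xi\otimes\cL_\xi$, where the $\Lambda^\xi$ are $K(b)$-stable and
\[
p^h\Lambda_1^\vee\subset\Lambda^\xi\subset p^{-h}\Lambda_1^\vee .
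\]
Sums and intersections of moderate lattices are moderate. We have $b-c-2h\ge2h$. Hence a moderate lattice $W$ is $K(b)$-stable, and $W/p^{2h}$ is isomorphic to a direct sum of $\dim V$ modules $\Lambda^\xi/p^{2h}$. Write $\ol H(W)$ for the image of $H^q(W)$ in $Y$.

\begin{lem}\label{l:exact}
We have $\dim Y\sim\dim Y_!\sim D$. Uniformly for moderate $W_1$ and $W_2$,
\[
\len\frac{\ol H(W_1)+\ol H(W_2)}{\ol H(W_1)}=|\chi|\,\len\frac{W_1+W_2}{W_1}+o(nD).
\]
\end{lem}

\begin{proof}
Call a module \emph{negligible} if its length is $o(nD)$. Let $W$ be moderate. By Lemma~\ref{l:luck}, $H^i(W/p^{2h})$ is negligible for $i\neq q$, and $H^i_\partial(W/p^{2h})$ is negligible for all $i$. Now $H^i(W)/p^{2h}$ embeds in $H^i(W/p^{2h})$, and likewise for the boundary. So $H^i(W)$ for $i\ne q$, and $H^q_\partial(W)$, have rank $o(D)$. The first assertion follows from the Euler characteristic and the boundary exact sequence.

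The module $H^q(W)[p^{2h}]$ is a quotient of $H^{q-1}(W/p^{2h})$. We conclude that a module killed by $p^{2h}$ is negligible if it is a subquotient of the torsion of $H^q(W)$, or of $H^i(W)$ with $i\ne q$.

Put $W_0=W_1+W_2$. The module $W_0/W_1$ is killed by $p^{2h}$. By the long exact sequence, $H^i(W_0/W_1)$ is negligible for $i\ne q$, and the length of $H^q(W_0/W_1)$ is that of $\ol H(W_0)/\ol H(W_1)$ up to $o(nD)$. The alternating sum of these lengths is $\chi\len(W_0/W_1)$. Thus
\[
\len\bigl(\ol H(W_0)/\ol H(W_1)\bigr)=|\chi|\len(W_0/W_1)+o(nD).
\]
Finally, the cokernel of $H^q(W_1)\oplus H^q(W_2)\to H^q(W_0)$ is killed by $p^{2h}$ and embeds in $H^{q+1}(W_1\cap W_2)$. So it is negligible, and we may replace $\ol H(W_0)$ by $\ol H(W_1)+\ol H(W_2)$.
\end{proof}

\subsection{The Hodge polygon}
The integral structure on $Y$ mentioned in the introduction is
\[
\Lambda_Y:=\ol H(\Lambda_1^\vee\otimes\cL).
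\]
It is stable under the Hecke operators away from $p$.

\begin{prop}\label{p:hodge}
Fix a dominant $\eta$. Then $p^C\Lambda_Y\subset U_\eta\Lambda_Y\subset p^{-C}\Lambda_Y$. Let $\epsilon>0$ be small, and let $m$ be $\lfloor\epsilon n\rfloor$ or $2\lfloor\epsilon n\rfloor$. Then the numbers $a_i(\Lambda_Y,U_\eta^m\Lambda_Y)/m$ are equidistributed for $\kappa_\eta$.
\end{prop}

\begin{proof}
Let $z=\eta(p)^m$ with $0\le m\le2\epsilon n$, and put $W_z=\Lambda_z^\vee\otimes z\cL$. For small $\epsilon$ this lattice is moderate, and $z\cL$ is $K(b)$-stable. The module $W_z$ is induced from the representation $\psi_X^{-1}\otimes z\cL$ of $J_z$. By Shapiro's lemma, evaluation at $u_z$ identifies $\ol H(W_z)$ with the image of $H^q(S_{J_zK^p},\psi_X^{-1}\otimes z\cL)$ in $\mathcal H$. Translation by $z$ carries the image of $H^q(S_{JK^p},\psi_X^{-1}\otimes\cL)$ onto this lattice. So Lemma~\ref{l:U} gives
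\[
U_\eta^m\Lambda_Y=\ol H(W_z).
\]

The relative position of $\Lambda_1^\vee\otimes\cL$ and $W_z$ consists of the numbers
\begin{equation}\label{e:pos}
m\langle\xi_0,\eta\rangle-a_i(\Lambda_1,\Lambda_z),
\end{equation}
where $\xi_0$ runs over the weights of $V$ with multiplicity. They are at most $Cm$ in absolute value. The case $m=1$ gives the first assertion.

Now let $m$ be as in the statement. By Lemma~\ref{l:pol} and \eqref{e:DH}, the numbers \eqref{e:pos} divided by $m$ are equidistributed for $\kappa_\eta$. For any two lattices and any integer $s$,
\[
\len\bigl((\Lambda+p^{-s}\Lambda')/\Lambda\bigr)=\sum_i\max\bigl(0,\,s-a_i(\Lambda,\Lambda')\bigr).
\]
Fix $t\in[-C,C]$ and take $s=\lfloor tm\rfloor$. For small $\epsilon$ the lattice $p^{-s}W_z$ is moderate. Since $m\asymp n$, Lemma~\ref{l:exact} gives
\[
\frac1{\dim Y}\sum_i\max\Bigl(0,\,t-\frac{a_i(\Lambda_Y,U_\eta^m\Lambda_Y)}m\Bigr)\longrightarrow\int\max(0,t-x)\,d\kappa_\eta(x).
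\]
These test functions and the constants span a dense subspace of the continuous functions on $[-C,C]$.
\end{proof}

This proves Theorem~\ref{t:U}.(i).

\section{Langlands functoriality}\label{s:funct}

The following is a variant of Hypotheses 10.1 and 11.4 of \cite{ST16}, with a weak compatibility at $p$ added. It is needed for a single $L$-morphism.

\begin{hypo}\label{h:lift}
There are a number field $F'$, an $L$-morphism $r:{}^LG\to{}^L(\Res_{F'/\Q}\GL_d)$ between finite Galois forms of the $L$-groups, a finite set of primes $\Sigma$ and a constant $C$ with the following property. For each pair $(p,n)$ under consideration and each $\pi\in\cF_{p,n}$ there is an isobaric representation $\Pi$ of $\GL_d(\A_{F'})$ such that:
\begin{enumerate}[(i)]
\item $\Pi_\ell=r_*\pi_\ell$ for $\ell\notin\Sigma\cup\{p\}$, and the cuspidal summands of $\Pi$ have central characters trivial on the diagonal $\R_{>0}$;
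\item the analytic conductor of $\Pi$ is at most $p^{Cn}$;
\item the $\pi\in\cF_{p,n}$ with a given $\Pi$ have at most $C$ distinct components $\pi_p$.
\end{enumerate}
\end{hypo}

We may assume that $G$, $K$ and $r$ are unramified outside $\Sigma$. For $\mathrm{PGL}_2$ the hypothesis holds with $\Pi=\pi$.

\begin{prop}\label{p:classical}
For the groups of Corollary~\ref{c:main}, Hypothesis~\ref{h:lift} holds for all pairs $(p,n)$ with $p$ sufficiently large.
\end{prop}

\begin{proof}
Let $r$ be the standard representation, or standard base change in the unitary case. By \cite[Thm.~1.5.2]{Art13} and \cite[Thm.~2.5.2]{Mok15}, $\pi$ belongs to the packet of a global parameter. If the Arthur $\mathrm{SL}_2$ of this parameter were non-trivial, the infinitesimal character of $\pi$ would take the value $1$ on some coroot. This is impossible because $\lambda$ is regular. So the parameter is an isobaric sum $\Pi$ of self-dual or conjugate self-dual cuspidal representations, and (i) holds. The component $\pi_p$ lies in the local packet attached to $\Pi_p$, whose size is bounded in terms of $G$. This is (iii).

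The archimedean conductor of $\Pi$ is bounded in terms of $\lambda$. For $\ell\in\Sigma$ the component $\pi_\ell$ lies in a fixed finite set of Bernstein components. The restriction of its parameter to inertia depends only on the component \cite{Moe07,Xu17}, so the conductor at $\ell$ is bounded. Finally $\pi_p$ has depth $O(n)$. For $p$ large, a tempered packet containing a representation of depth at most an integer $j$ has a parameter of depth at most $j+1$. This is due to Ganapathy and Varma \cite{GV17} for symplectic and orthogonal groups and to Oi \cite{Oi} for unitary groups. Parabolic induction preserves depth, so the conductor of $\Pi_p$ is $p^{O(n)}$. This proves (ii).
\end{proof}

\section{A bound on congruences}\label{s:cong}

In this section we assume Hypothesis~\ref{h:lift}. Let $\Pi_1,\dots,\Pi_s$ be the distinct lifts of the representations that contribute to \eqref{e:cusp}. Choose $Q=p^{Cn}$ larger than $s$ and larger than their analytic conductors.

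\subsection{Linear independence of Hecke eigenvalues}
Let $\fq$ be a prime of $F'$ not above $\Sigma\cup\{p\}$. Write $e_{i,\fq}(\Pi)$ for the $i$-th elementary symmetric function of the Satake parameters of $\Pi_\fq$. A \emph{monomial} is a finite product of functions $e_{i,\fq}$. Its \emph{norm} is the corresponding product of the numbers $(\mathrm N\fq)^i$.

The next lemma uses the almost orthogonality of coefficients that comes from Rankin--Selberg theory, as in \cite{DK00} and \cite{Bru06}.

\begin{lem}\label{l:RS}
There is a constant $C_1$ such that the vectors $(f(\Pi_1),\dots,f(\Pi_s))$ span $\C^s$ as $f$ runs over the monomials of norm at most $Q^{C_1}$.
\end{lem}

\begin{proof}
Write $\mathsf L$ for Rankin--Selberg $L$-functions without their factors above $\Sigma\cup\{p,\infty\}$. Let $\sigma$ and $\sigma'$ be cuspidal summands of some of the $\Pi_j$. In the half-plane $\operatorname{Re}w\ge\frac12$ the function $\mathsf L(w,\sigma'\times\tilde\sigma)$ is holomorphic, except for a simple pole at $w=1$ when $\sigma'=\sigma$. Away from the pole it is bounded by $(Q|w|)^{C}$ \cite[\S1]{Bru06}. Its value at $w=1$, or its residue there if $\sigma'=\sigma$, has absolute value at least $Q^{-C}$ \cite[Thms.~3 and~5]{Bru06}. The omitted finite Euler factors do not affect these bounds. Indeed their number is bounded, and their parameters satisfy the Luo--Rudnick--Sarnak estimate.

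Fix a smooth function supported in $[1,2]$ whose Mellin transform $\Phi$ has $\Phi(1)=1$. For $1\le a\le d$ and $x\ge 2$ put
\[
f_{\sigma,a}(\Pi)=\frac1{2\pi i}\int_{(2)}\mathsf L(w,\Pi\times\tilde\sigma)\,(w-1)^{a-1}\Phi(w)\,x^{w-1}\,dw .
\]
The function $(w-1)^{a-1}\Phi(w)$ is again the Mellin transform of a function supported in $[1,2]$. So $f_{\sigma,a}$ is a linear combination of monomials of norm at most $2x$.

Move the contour to $\operatorname{Re}w=\frac12$. The new integral is $O(Q^Cx^{-1/2})$, and the residue at $w=1$ is always $O(Q^C(\log x)^d)$. The residue vanishes if $\sigma$ occurs in $\Pi$ fewer than $a$ times. It has absolute value at least $Q^{-C}$ if $\sigma$ occurs exactly $a$ times.

Let $f_j$ be the product of the $f_{\sigma,a}$, where $\sigma$ runs over the distinct summands of $\Pi_j$ and $a$ is the multiplicity of $\sigma$. If $k\ne j$, some $\sigma$ occurs in $\Pi_k$ less often than in $\Pi_j$, since both have degree $d$. So if $x$ is a large power of $Q$, then $|f_j(\Pi_j)|\ge Q^{-C}$ and $|f_j(\Pi_k)|\le Q^Cx^{-1/3}$ for $k\neq j$. Since $s\le Q$, the matrix $(f_j(\Pi_k))$ is then diagonally dominant. Its rows are combinations of monomials of norm at most $(2x)^d$.
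\end{proof}

\subsection{Integral Hecke operators}
Fix a lattice in $V$ over the integers of $E_0$ whose adelic completion is $K$-stable. Consider the operators $l\cdot[K^pgK^p]$, where $g$ is trivial at $\Sigma\cup\{p\}$ and $l$ is an integer such that $lg$ preserves this completion. Call a linear combination $t$ of them \emph{integral} if its coefficients are algebraic integers. Writing $t=\sum c_g[K^pgK^p]$, define the \emph{size} of $t$ to be the maximum of $\sum|\gamma(c_g)|\,[K^pgK^p:K^p]$ over $\gamma\in\mathrm{Gal}(\ol\Q/\Q)$. Size is submultiplicative.

An integral operator preserves a lattice in cohomology, so its eigenvalues on $Y_!$ are algebraic integers. Their conjugates are eigenvalues of the conjugate operators on interior cohomology with conjugate coefficients. That cohomology is again cuspidal, so the conjugates are bounded by the size.

The pullback of $e_{i,\fq}$ under $r$ is a function of the Satake parameter at the prime $\ell$ below $\fq$. It belongs to a finite list of regular functions defined over $\ol\Q$. Its inverse Satake transform is therefore supported on cocharacters of bounded length, and the coefficients are given by finitely many Laurent polynomials in $\ell^{1/2}$; compare \cite[\S2]{ST16}. Taking products, we obtain:
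\begin{equation}\label{e:size}
\parbox{0.85\textwidth}{for each monomial $f$ of norm at most $x$ there is an integral operator of size at most $x^C$ which acts on every $\pi$ by $f(\Pi)$ times a fixed non-zero integer.}
\end{equation}

\subsection{The colength of the eigenlattices}
Put $\Lambda_!=\Lambda_Y\cap Y_!$.

\begin{prop}\label{p:cong}
After enlarging $E$, there is a decomposition $Y_!=\bigoplus_{j=1}^sY_j$, stable under all $U_\eta$, with two properties. The minimal polynomial of $U_\eta$ on $Y_j$ has bounded degree, and $\bigoplus(\Lambda_!\cap Y_j)$ has colength $O(nD)$ in $\Lambda_!$.
\end{prop}

\begin{proof}
The space $Y_!$, with its operators $U_\eta$ and its double coset operators, has a model over the number field $k_0=E_0(\mu_{p^n})$. Over $\ol\Q$ this model is the direct sum of the eigenspaces belonging to $\Pi_1,\dots,\Pi_s$. On each of them the minimal polynomial of $U_\eta$ has degree at most $C|\Omega|$, by Hypothesis~\ref{h:lift}.(iii) and Lemma~\ref{l:U}.(iii). Every embedding $\ol\Q\to\ol\Q_p$ that agrees with $\iota$ on $k_0$ turns this into a decomposition $Y_!=\bigoplus Y_j$. We will choose the embedding.

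\emph{Step 1. Choice of the embedding.}
Order the eigenspaces so that their dimensions satisfy $D_1\ge\dots\ge D_s$, and put $D_{s+1}=0$. Let $\mathcal T$ be the set of operators given by \eqref{e:size} for the monomials in Lemma~\ref{l:RS}. Write $\Pi_j(t)$ for the eigenvalue of $t\in\mathcal T$ on the $j$-th eigenspace. For each $j$ the first $j$ rows of the matrix $(\Pi_k(t))$ have a non-zero $j\times j$ minor $\beta_j$. It is an algebraic integer whose conjugates are at most $Q^{Cj}$ in absolute value. Put
\[
\beta=\prod_j\beta_j^{\,D_j-D_{j+1}}.
\]
Since $\sum j(D_j-D_{j+1})=\dim Y_!$, the conjugates of $\beta$ are at most $p^{CnD}$. By the product formula, the mean of $v(\beta)$ over all embeddings of $k_0(\beta)$ in $\ol\Q_p$ is $O(nD)$.

The prime $p$ is totally ramified in $\Q(\mu_{p^n})$. So the embeddings that induce on $k_0$ the same place as $\iota$ form a proportion at least $1/[E_0:\Q]$. One of them has $v(\beta)=O(nD)$. After composing it with an automorphism of $\ol\Q_p$, we may assume that it agrees with $\iota$ on $k_0$. Extend it to $\ol\Q$ and use it to define the $Y_j$.

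\emph{Step 2. The colength is at most $v(\beta)$.}
Let $I_j\subset\cO^j$ be the lattice spanned by the vectors $(\Pi_1(t),\dots,\Pi_j(t))$ with $t\in\mathcal T$. Its colength $\Delta_j$ is at most $v(\beta_j)$. Put $\Delta_0=0$. The projection $I_j\to I_{j-1}$ is onto, so $I_j$ contains a vector $(0,\dots,0,x_j)$ with $v(x_j)=\Delta_j-\Delta_{j-1}$. Thus some operator preserves $\Lambda_!$, kills $Y_1,\dots,Y_{j-1}$, and acts on $Y_j$ by $x_j$.

Put $\Lambda^{(j)}=\Lambda_!\cap(Y_1\oplus\dots\oplus Y_j)$. It follows that $x_j$ kills the quotient of $\Lambda^{(j)}$ by $\Lambda^{(j-1)}\oplus(\Lambda_!\cap Y_j)$. This quotient is generated by $D_j$ elements. So the colength in the proposition is at most
\[
\sum_jD_j(\Delta_j-\Delta_{j-1})=\sum_j(D_j-D_{j+1})\Delta_j\le v(\beta)=O(nD).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{A single type}
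For a function $f$ on $\fa/\Omega$ and $X\in L^*$, put
\[
\hmu_{p,n,X}(f):=\frac1D\sum_\pi m(\pi)\,\dim(\pi^{p,\infty})^{K^p}\,\dim\Hom_{K(b)}(\tau_X,\pi_p)\,f(\nu(\pi)),
\]
where $\pi$ runs over the distinct members of $\cF_{p,n}$.

\begin{thm}\label{t:type}
Assume Hypothesis~\ref{h:lift}. Along any sequence $(p,n,X)$ as in \S\ref{sub:setup}, the slopes of each $U_\eta$ on $Y$ are equidistributed for $\kappa_\eta$, and $\hmu_{p,n,X}\to\hmu_T$.
\end{thm}

\begin{proof}
Fix a dominant $\eta$. Apply Proposition~\ref{p:NH} to $(Y_!,\Lambda_!,U_\eta)$ with $m=\lfloor\epsilon n\rfloor$. By Lemma~\ref{l:exact} the subspace $Y_!$ has codimension $o(D)$ in $Y$. So conditions (i) and (ii) follow from Proposition~\ref{p:hodge} and (L2). Condition (iii) is Proposition~\ref{p:cong}. Hence the slopes on $Y_!$, and therefore on $Y$, are equidistributed for $\kappa_\eta$.

The operators $U_\eta$ commute. To each joint eigenvalue on $Y_!$, counted with its algebraic multiplicity, attach the vector $\nu\in X^*(A)_\R$ such that the slope of $U_\eta$ is $\langle\nu-\rho_N,\eta\rangle$ for all dominant $\eta$. We have $v(\delta_P^{1/2}(\eta(p)))=-\langle\rho_N,\eta\rangle$. So by Lemma~\ref{l:U}.(iii), every $\nu$ arising from the summand of $\pi$ in \eqref{e:cusp} has image $\nu(\pi)$ in $\fa/\Omega$.

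The vectors $\nu$ lie in a fixed compact set by Proposition~\ref{p:hodge}. We have just shown that for each dominant $\eta$, the law of $\langle\nu,\eta\rangle$ tends to the law of $\langle\xi,\eta\rangle$ with $\xi$ drawn from $\hmu^{\rm DH}$. The dominant cocharacters are Zariski dense, so the powers of the functions $\langle\cdot,\eta\rangle$ span all polynomials on $X^*(A)_\R$. Hence the law of $\nu$ tends to the law of $\xi|_A=\av_T(\xi)$.
\end{proof}

This contains Theorem~\ref{t:U}.(ii).

\subsection{Conclusion}
Let $f$ be bounded and continuous. Applying \eqref{e:kirillov} to each $\pi_p^{K(n)}$ gives
\begin{equation}\label{e:final}
\sum_{\pi\in\cF_{p,n}}f(\nu(\pi))=[K(b):K(n)]\,|\chi|\,\dim V\int_{L^*}\hmu_{p,n,X}(f)\,dX .
\end{equation}
The integrand is bounded uniformly in $p$, $n$ and $X$, because $Y$ is computed by a complex of dimension $O(D)$.

It suffices to prove Theorem~\ref{t:main} along a subsequence of any given subsequence. So we may assume that $p_k$ is constant or tends to infinity.

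If $p_k=p$ is constant, almost every $X$ is regular semisimple. By Theorem~\ref{t:type} in case (a) and dominated convergence, the integral in \eqref{e:final} tends to $\hmu_p(f)$.

If $p_k\to\infty$, the set of $X$ with regular semisimple reduction has measure tending to $1$. On this set $\hmu_{p_k,n_k,X}(f)-\hmu_{T_X}(f)$ tends to $0$ uniformly. Otherwise, since there are finitely many types of unramified tori, some sequence of kind (b) would contradict Theorem~\ref{t:type}. So the integral is $\hmu_{p_k}(f)+o(1)$.

Dividing \eqref{e:final} by the same identity for $f=1$ proves Theorem~\ref{t:main}. Corollary~\ref{c:main} follows from it by Proposition~\ref{p:classical} and Lemma~\ref{l:ST}. \qed

\end{document}
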